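\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\D}{\partial}
\newcommand{\na}{\nabla}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{Uniqueness and non-uniqueness for the lake equations with rough topography: the critical H\"older exponent is $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

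\begin{document}
\maketitle

\begin{abstract}
We consider the lake equations in a domain $\{\vp>0\}$ with depth $b=c\,\vp^a$, where $a\ge0$ and $c>0$. Solutions with bounded potential vorticity are shown to be global and unique when $c\in C^{1/2}$ and $\vp\in C^{1,1/2}$. Earlier results for vanishing depth required $C^3$ regularity. The exponent $1/2$ is optimal: for every $a\ge 0$, uniqueness fails in a disc for some $c$ which is $C^\alpha$ for all $\alpha<1/2$. For the 2D Euler equations, Yudovich's uniqueness theorem holds in every simply connected bounded $C^{1,1/2}$ domain, and it fails in one which is $C^{1,\alpha}$ for all $\alpha<1/2$.
\end{abstract}

\section{Introduction}

The mean horizontal velocity $v(t,z)$, $z=(x,y)$, of a shallow inviscid fluid with surface $\Omega\subset\RR^2$ and depth $b(z)$ is modelled by the lake equations
\begin{equation}\label{Lake}
\left\{\begin{aligned}
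&\D_t(bv)+\div(bv\otimes v)+b\na p=0,\qquad \div(bv)=0\quad\hbox{in }\Omega,\\
&(bv)\cdot n=0\quad\hbox{on }\D\Omega .
\end{aligned}\right.
\end{equation}
The potential vorticity $\omega=b^{-1}\curl v$ is transported by $v$. We ask how regular the lake has to be for a bounded initial vorticity to determine the motion.

\medskip
\noindent{\it Constant depth: the 2D Euler equations.}
Yudovich \cite{Yu} proved existence and uniqueness in smooth domains. Existence persists in all bounded simply connected domains \cite{GL}. Uniqueness is known in $C^{1,1}$ domains with finitely many acute corners \cite{LMW,DT}, and in much rougher domains if the vorticity is constant near the boundary \cite{LZ,HZ}. For arbitrary bounded vorticity, Agrawal and Nahmod \cite{AN} obtained uniqueness in $C^{1,\alpha}$ domains whose boundary is also $H^{3/2}$. This covers all $C^{1,\alpha}$ domains with $\alpha>1/2$, and they point out that it does not cover the range $\alpha\le1/2$. The recent examples of non-uniqueness in the plane \cite{Ch,Co,HQSZ} have unbounded vorticity. We know of no earlier example with bounded vorticity in a bounded domain.

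\medskip
\noindent{\it Variable depth: the lake equations.}
Smooth depths bounded from below were treated in \cite{LOT}. Bresch and M\'etivier \cite{BM} proved existence and uniqueness for $b=\vp^a$, where $a>0$ and $\vp$ is a $C^\infty$ defining function of $\Omega$. Their main tool is the estimate $\|\na v\|_{L^p}\le Cp\|\curl v\|_{L^p}$. Lacave, Nguyen and Pausader \cite{LNP} allowed islands and depths $c\,\vp^a$ with $c,\vp\in C^3$. They also constructed solutions in very rough lakes, leaving their uniqueness open. Al Taki and Lacave \cite{AL} showed that $v$ is log-Lipschitz when $c,\vp\in C^3$.

\medskip
In this paper, $\Omega=\{\vp>0\}$ is a bounded simply connected domain, $\na\vp\neq0$ on $\D\Omega$, and
\begin{equation}\label{b}
b=c\,\vp^a,\qquad a\ge0,\qquad c>0\hbox{ on }\overline\Omega .
\end{equation}
We say that the lake is \emph{of class $\alpha$} if $c\in C^\alpha(\overline\Omega)$ and $\vp\in C^{1,\alpha}(\RR^2)$. For each $a\ge0$, we prove that uniqueness holds in all lakes of class $\alpha$ if and only if $\alpha\ge1/2$.

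In a lake of class $1/2$ the velocity is in general only $C^{1/2}$, even in the interior. We construct a single change of variables which makes all the velocity fields with bounded curl log-Lipschitz. The idea of repairing the velocity by a change of variables comes from \cite{LMW} and especially \cite{AN}, where it relies on the Riemann map. Here it is implemented with Bony's paraproduct \cite{Bo}, through expansions of increments like those used for controlled rough paths \cite{Gu}.

The counterexamples use the fact that a small patch of corrugations delays the particles which cross it. Below the exponent $1/2$, the delay can be so sensitive to the streamline that a tiny transversal displacement becomes a large longitudinal one. The displaced vorticity then deflects larger vortices, which meet the next patch. Infinitely many such steps fit into a finite time. The mechanism is reminiscent of the chains of echoes near the Couette flow \cite{DM}.

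The results are stated in Section 2. Sections 3 and 4 contain the elliptic estimates, and Section 5 derives well-posedness from them. The lakes of the counterexamples are built in Section 6, and the two solutions in Section 7.

\section{Main results}

We write $\na^\perp=(\D_y,-\D_x)$, $\curl v=\D_xv_2-\D_yv_1$ and
$$\ell(r)=r\log(e+1/r).$$
The function $\ell$ is increasing and concave, and $\ell(r)/r$ is decreasing. For $f\in L^2(\Omega)$, let $\Psi=Kf$ be the variational solution of
\begin{equation}\label{stream}
-\div(b^{-1}\na\Psi)=f
\end{equation}
in the Hilbert space $\{\Psi\in H^1_0(\Omega):b^{-1/2}\na\Psi\in L^2\}$. We use the vorticity-stream formulation of \cite{BM}.

\begin{defi}\label{def}
A weak solution on $[0,T]$ with datum $\omega_0\in L^\infty(\Omega)$ is a pair $(v,\omega)$ such that

{\rm i)} $\omega\in L^\infty([0,T]\times\Omega)$ and $b\omega\in C^0([0,T];L^\infty_{w*}(\Omega))$;

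{\rm ii)} $bv=\na^\perp K(b\omega)$;

{\rm iii)} for $\phi\in C^1([0,T]\times\overline\Omega)$ and $t\le T$,
$$\int_\Omega b\,\omega(t)\phi(t)-\int_\Omega b\,\omega_0\phi(0)=\int_0^t\!\!\int_\Omega b\,\omega\,(\D_t\phi+v\cdot\na\phi).$$
It is global if this holds for all $T$.
\end{defi}

\begin{theo}\label{thWP}
Consider a lake of class $1/2$.

{\rm i)} {\bf (Regularity)} The velocity of a weak solution is continuous on $[0,T]\times\overline\Omega$, bounded in $C^{1/2}(\overline\Omega)$ and tangent to $\D\Omega$. It has a unique flow $Z(t,\cdot)$, made of homeomorphisms of $\overline\Omega$ which preserve $b\,dz$, and $\omega(t,Z(t,z))=\omega_0(z)$.

{\rm ii)} {\bf (Existence)} Every $\omega_0\in L^\infty(\Omega)$ is the datum of a global weak solution.

{\rm iii)} {\bf (Uniqueness)} This solution is unique. If a sequence of data converges weak-$*$ in $L^\infty$, the velocities and the flows converge uniformly on $[0,T]\times\overline\Omega$.
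\end{theo}

The hypothesis is sharp up to a power of a logarithm. Put
$$\mu(r)=r^{1/2}\log^{35}(e+1/r).$$

\begin{theo}\label{thNU}
{\rm i)} {\bf (Rough bottom)} Let $\Omega$ be the unit disc, $\vp=1-|z|^2$ and $a\ge0$. There is a positive function $c$ on $\overline\Omega$, smooth away from the centre and with modulus of continuity $O(\mu)$, for which two distinct global weak solutions have the same datum $\omega_0\in L^\infty$.

{\rm ii)} {\bf (Rough shore)} Let $b\equiv1$. There is a bounded simply connected $C^1$ domain, whose boundary is smooth except at one point and whose unit tangent has modulus of continuity $O(\mu)$, in which two distinct global weak solutions of the Euler equations have the same datum $\omega_0$, with $0\le\omega_0\le1$.
\end{theo}

Both lakes are of class $\alpha$ for every $\alpha<1/2$. Theorem \ref{thWP} rests on the following substitute for the Calder\'on--Zygmund inequality.

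\begin{theo}\label{thEll}
For every lake of class $1/2$ there are a constant $C$ and a bi-Lipschitz $C^{1,1/2}$ diffeomorphism $H$ of $\RR^2$ with the following property. For all $f\in L^\infty(\Omega)$, the field $v=b^{-1}\na^\perp Kf$ satisfies
\begin{equation}\label{holder}
\|v\|_{C^{1/2}(\overline\Omega)}\le C\|f\|_{L^\infty},\qquad v\cdot n=0\hbox{ on }\D\Omega,
\end{equation}
\begin{equation}\label{LL}
|DH(z')v(z')-DH(z)v(z)|\le C\|f\|_{L^\infty}\,\ell(|z'-z|),\qquad z,z'\in\overline\Omega .
\end{equation}
\end{theo}

\begin{rem}
The map $H$ cannot be omitted. Where $b$ depends only on $y$, the field $v=(0,1/b)$ satisfies $\div(bv)=\curl v=0$ and is no smoother than $b$. For the same reason, the $W^{1,p}$ regularity of \cite{BM} does not extend to our setting.
\end{rem}

\begin{rem}
For $a=0$, Theorem \ref{thNU} shows that neither of the two exponents in the hypotheses on $c$ and $\vp$ can be lowered. For $a>0$ it shows this for $c$. We do not decide whether a rougher shore is admissible when $a>0$ and $c$ is smooth. The power $35$ has not been optimized.
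\end{rem}

By \emph{Schauder's estimate} we mean the following statement and its rescaled versions \cite[\S8.11]{GT}. If $A\in C^\alpha$ is uniformly elliptic and $\div(A\na\psi)=f+\div F$ in $B_1$, then
$$\|\na\psi\|_{C^\alpha(B_{1/2})}\le C\big(\|\na\psi\|_{L^2(B_1)}+\|f\|_{L^\infty}+[F]_{\alpha}\big).$$
The same holds in half discs if $\psi$ vanishes on the flat side.

\section{Estimates near the shore}

Near a point of $\D\Omega$, after a rigid motion, $\Xi(x,y)=(x,\vp(x,y))$ is a diffeomorphism. It transforms \eqref{stream} into an equation of the form
\begin{equation}\label{flat}
-\div(y^{-a}A\na\psi)=f\quad\hbox{in }Q_r=\,]-r,r[\,\times\,]0,r[\,,\qquad\psi_{|y=0}=0 .
\end{equation}
In a lake of class $\alpha$, the matrix $A$ is symmetric, uniformly elliptic and $C^\alpha$. Solutions are understood in $H^1(Q_r)$ and test functions in $H^1_0(Q_r)$, both with finite energy $\int y^{-a}|\na\psi|^2$. We set
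$$u=y^{-a}\na\psi,\qquad \|u\|_r^2=r^{-2-a}\int_{Q_r}y^a|u|^2,\qquad e_2=(0,1).$$
The next result belongs to the family of higher order boundary Harnack principles, see \cite{DS,STV,TTV}. We prove the form that we need by Campanato's method.

\begin{prop}\label{propB}
Let $0<\alpha<1$, $A\in C^\alpha$, and let $\psi$ solve \eqref{flat} in $Q_1$ with $\|u\|_1+\|f\|_{L^\infty}\le1$.

{\rm i)} One has $\|u\|_{C^\alpha(\overline Q_{1/2})}\le C$, and $u_1=0$ on $\{y=0\}$.

{\rm ii)} If $u(z_0)=0$ at $z_0=(x_0,0)$, $|x_0|\le1/2$, then $|u(z)|\le C\ell(|z-z_0|)$ in $Q_{1/2}$.

{\rm iii)} For small $r$, equation \eqref{flat} with $f=0$ has a solution $h$ in $Q_{2r}$ such that $|y^{-a}\na h-e_2|\le1/2$ in $Q_r$.

\noindent The constant $C$ depends only on $a$, $\alpha$, the ellipticity of $A$ and $\|A\|_{C^\alpha}$.
\end{prop}

Let $\cP$ be the span of the fields $e_2$ and $(y,(a+1)x)$. They correspond to the solutions $y^{a+1}/(a+1)$ and $xy^{a+1}$ for $A=I$, $f=0$.

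\begin{lem}\label{lemconst}
If $A=I$ and $f=0$ in $Q_1$, there is $p\in\cP$ such that $|u(z)-p(z)|\le C|z|^2\|u\|_1$ in $Q_{1/2}$.
\end{lem}

\begin{proof}
Let $\|u\|_1=1$. By Caccioppoli's inequality for difference quotients, every $\D_x^j\psi$ is a solution in $Q_{7/8}$ with energy at most $C_j$. Integration in $y$ and Sobolev's inequality in $x$ give $|\D_x^j\psi|\le C_j$ in $Q_{3/4}$.

Suppose that $|\D_x^j\psi|\le C_jy^s$ in $Q_{3/4}$ for all $j$. We integrate
$$\D_y\D_x^ju_2=-y^{-a}\D_x^{j+2}\psi$$
from $y=3/4$, where interior estimates apply, and find $|\D_x^ju_2|\le C_j(1+y^{s-a})$. Hence $|\D_x^j\psi|\le C_j(y^{a+1}+y^{s+1})$. Starting from $s=0$, we reach $s=a+1$ in finitely many steps. The same identity now gives $\D_x^ju_2=\gamma^{(j)}(x)+O(y^2)$, for a function $\gamma$ with bounded derivatives. Finally,
$$u_1=y^{-a}\int_0^yt^a\D_xu_2(x,t)\,dt=\frac{\gamma'(x)\,y}{a+1}+O(y^3).$$
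Take $p=\gamma(0)e_2+\gamma'(0)(y/(a+1),x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propB}]
{\bf a)} Fix $z_0=(x_0,0)$ with $|x_0|\le1/2$. After a translation, a linear change of variables preserving $y$, and division by a constant, we may assume that $z_0=0$ and $A(0)=I$. The equation holds in some $Q_{r_0}$. For $r\le r_0$, let $\psi^0$ be the solution in $Q_r$ for $A=I$, $f=0$, with the boundary values of $\psi$. Testing with $\psi-\psi^0$ and using Poincar\'e's inequality in $x$, we get
$$\|u-u^0\|_r\le C(r^\alpha\|u\|_r+r).$$
Let $r_j=\theta^jr_0$ and $U_j=\|u\|_{r_j}$. Let $p_j=\gamma_je_2+\beta_j(y,(a+1)x)$ realize $E_j=\min_{p\in\cP}\|u-p\|_{r_j}$. We apply Lemma \ref{lemconst} to $u^0-p_j$ and fix $\theta$ small. This gives the first of the inequalities
\begin{equation}\label{iter}
\begin{gathered}
E_{j+1}\le\theta^{3/2}E_j+C(r_j^\alpha U_j+r_j),\\
|\gamma_{j+1}-\gamma_j|+r_j|\beta_{j+1}-\beta_j|\le CE_j .
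\end{gathered}
\end{equation}
The second follows from $\|p_{j+1}-p_j\|_{r_{j+1}}\le2\|u-p_j\|_{r_{j+1}}$. Summing, we obtain
$$U_j\le C+C\sum_{i\le j}E_i\le C+C\sum_{i<j}r_i^\alpha U_i .$$
By the discrete Gronwall lemma $U_j$ is bounded, so $E_j\le Cr_j^\alpha$. In particular $\gamma_j$ has a bounded limit $\gamma$. By \eqref{iter}, any bound $E_j\le Cr_j^s$ implies
\begin{equation}\label{decay}
\|u-\gamma e_2\|_r\le Cr^s\ \hbox{ if }0<s<1,\qquad\|u-\gamma e_2\|_r\le C\ell(r)\ \hbox{ if }s=1.
\end{equation}

{\bf b)} We return to the original variables, where \eqref{decay} holds with $s=\alpha$ around each point $(x_0,0)$, for some $\gamma=\gamma(x_0)$. Let $z_1=(x_0,y_1)$. The function $\psi-\gamma y^{a+1}/(a+1)$ solves \eqref{flat} with right-hand side $f+\gamma\div((A-A(z_1))e_2)$. Schauder's estimate in $B(z_1,y_1/2)$ gives
$$|u-\gamma(x_0)e_2|\le Cy_1^\alpha,\qquad[u]_\alpha\le C\qquad\hbox{on }B(z_1,y_1/4).$$
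Comparing overlapping discs, we see that $\gamma\in C^\alpha$, and i) follows.

{\bf c)} Suppose that $\gamma(x_0)=0$. A bound $U_j\le Cr_j^s$ yields $E_j\le Cr_j^{\min(s+\alpha,1)}$ by \eqref{iter}. Using \eqref{decay} finitely many times, we get $\|u\|_r\le C\ell(r)$ around $z_0$. The rescaled form of i) bounds $\sup_{Q_{r/2}}|u|$ by $C(\|u\|_r+r)$. This proves ii).

{\bf d)} Let $h$ be the solution in $Q_{2r}$ with $f=0$ and the boundary values of $y^{a+1}/(a+1)$. Since $\div(A(0)e_2)=0$, the energy estimate gives $\|y^{-a}\na h-e_2\|_{2r}\le Cr^\alpha$. After rescaling to $Q_1$, these fields are bounded in $C^\alpha(\overline Q_{1/2})$ by i). They therefore tend to zero uniformly there as $r\to0$.
\end{proof}

Since $b^{-1}\na\Psi=c^{-1}D\Xi^T(u\circ\Xi)$, part i), the energy estimate and the interior Schauder estimate prove \eqref{holder}.

\section{Construction of the change of variables}

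In this section the lake is of class $1/2$, and $v=b^{-1}\na^\perp Kf$ with $\|f\|_{L^\infty}\le1$. Given two points $z,z'$, we write
$$\delta g=g(z')-g(z),\qquad r=|z'-z|,\qquad d=\dist(z,\D\Omega).$$
Factors multiplying an increment are evaluated at $z$. The product of two increments of $C^{1/2}$ functions is $O(r)$, and this is the reason for the exponent $1/2$. The main step is to show that the roughness of $v$ is governed by a field which does not depend on $f$.

\begin{prop}\label{propW}
There is a compactly supported $W\in C^{1,1/2}(\RR^2;\RR^2)$, depending only on the lake, such that
\begin{equation}\label{contr}
\delta v=(\delta DW)\,v+O(\ell(r)),\qquad z,z'\in\Omega .
\end{equation}
\end{prop}

\subsection{Preliminary results}

Let $S_j$ be the convolution with a smooth, even, compactly supported mollifier at scale $2^{-j}$. For $J\ge 0$, define the paraproduct
$$T^J_\phi g=\sum_{j\ge J}(S_j\phi)\,g_j,\qquad g_j=S_{j+1}g-S_jg .$$
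H\"older norms on $\RR^2$ include the supremum norm. The following facts are standard.

\begin{lem}\label{lempara}
Let $g\in C^{1,1/2}(\RR^2)$. For bounded $\phi$, one has $T^J_\phi g\in C^{1,1/2}$ and $\|\na T^J_\phi g\|_{L^\infty}\le C_g2^{-J/2}\|\phi\|_{L^\infty}$. If $\phi\in C^{1/2}$, then
$$\delta\na T^J_\phi g=\phi\,\delta\na g+O(\ell(r)).$$
\end{lem}

\begin{proof}
For $k\le2$ we have $|\na^kg_j|\le C2^{j(k-3/2)}$. The product $(S_j\phi)g_j$ obeys the same bounds, multiplied by $\|\phi\|_{L^\infty}$. This gives the first two claims.

Let $\phi\in C^{1/2}$. The terms $g_j\na S_j\phi$ are $O(2^{-j})$ and have bounded gradients, so their sum has increments $O(\ell(r))$. Next,
$$\delta(S_j\phi\,\na g_j)-\phi\,\delta\na g_j=(\delta S_j\phi)\na g_j(z')+(S_j\phi-\phi)\,\delta\na g_j .$$
This is $O(r)$ if $2^{-j}\ge r$ and $O(r^{1/2}2^{-j/2})$ otherwise, so the sum is $O(\ell(r))$. Finally, $\na g-\sum_{j\ge J}\na g_j=\na S_Jg$ is Lipschitz.
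\end{proof}

Extend $\log c$ to a compactly supported $C^{1/2}$ function. Let $\Lambda$ be the Newtonian potential with $\Delta\Lambda=-\log c$. The matrix $\Gamma=\na^2\Lambda$ is symmetric and $C^{1/2}$.

\begin{lem}\label{lemint}
Let $R\le d/4$ and $M\ge R$. Suppose that $\div(bw)=0$, $|\curl w|\le1$ and $|w|\le M$ in $B(z,2R)$. Then, for $r\le R/4$,
$$|\delta w-(\delta\Gamma)w|\le C\big(Mr/R+(1+MR^{-1/2})\,\ell(r)\big).$$
\end{lem}

\begin{proof}
Put $M'=MR^{-1/2}$. Schauder's estimate for the stream function gives $[w]_{1/2}\le CM'$ in $B(z,R)$. In this disc,
$$g:=\div(cw)=-ac\,w\cdot\na\vp/\vp\quad\hbox{satisfies}\quad|g|+R^{1/2}[g]_{1/2}\le CM/R .$$
Let $c_0,w_0,\Gamma_0$ be the values at $z$, and $\tilde w=w-(\Gamma-\Gamma_0)w_0$. The field $\Gamma w_0$ is a gradient, with divergence $-\div(w_0\log c)$. Hence $\curl\tilde w=\curl w$ and $\div\tilde w=g/c_0-\div F$, where
$$F=\Big(\frac c{c_0}-1\Big)(w-w_0)+\Big(\frac c{c_0}-1-\log\frac c{c_0}\Big)w_0 .$$
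This expression is quadratic in the increments, so
\begin{equation}\label{quad}
|F|+s^{1/2}[F]_{1/2}\le CM's\quad\hbox{on }B(z,s),\quad s\le R .
\end{equation}
Let $E=\frac1{2\pi}\log|\cdot|$, and let $\chi$ be a standard cut-off for $B(z,R)$, equal to $1$ on $B(z,R/2)$. On the latter disc,
$$\tilde w=-\na^\perp E*(\chi\curl w)+\na E*(\chi g/c_0)-\na\div E*(\chi F)+w_1,$$
with $w_1$ harmonic. The first three terms and $\tilde w$ are $O(M)$, so $\delta w_1=O(Mr/R)$. By the classical potential estimates, the first two terms have increments $O(\ell(r))$ and $O(Mr/R)$.

For the third term, split $\chi F$ smoothly into a piece supported in $B(z,8r)$ and $O(\log(R/r))$ pieces supported in dyadic annuli outside $B(z,4r)$. By \eqref{quad}, the singular integral of the first piece is $O(M'r)$. That of each other piece has gradient $O(M')$ in $B(z,2r)$. The total increment is $O(M'\ell(r))$.
\end{proof}

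\subsection{Proof of Proposition \ref{propW}}

It suffices to construct $W$ near each point of $\overline\Omega$. Indeed, if $(\theta_i)$ is a smooth finite partition of unity, then $\delta D(\sum\theta_iW^i)=\sum\theta_i\,\delta DW^i+O(r)$, and \eqref{contr} is trivial when $r$ is bounded below. Near an interior point, Lemma \ref{lemint} shows that $W=\na\Lambda$ is suitable. We now work near a boundary point.

\medskip
{\bf a)} Pull back by $\Xi$ the solution $h$ of Proposition \ref{propB} iii), and set
$$V=b^{-1}\na^\perp h,\qquad\rho=((a+1)h)^{1/(a+1)} .$$
The field $V$ is $C^{1/2}$, curl free, tangent to $\D\Omega$, and does not vanish. Thus $V=\na k$ with $k\in C^{1,1/2}$. In the flat variables $h/y^{a+1}=\int_0^1s^au_2(x,sy)\,ds$, where $u=y^{-a}\na h$. So $\rho/\vp$ is $C^{1/2}$ and bounded below. If $\mathsf J$ is the rotation by $\pi/2$, then
\begin{equation}\label{rho}
\na\rho=(\vp/\rho)^ac\,\mathsf JV .
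\end{equation}
Therefore $\rho\in C^{1,1/2}$, and $(V,\na\rho)$ is an orthogonal frame. We extend $k$, $\rho$ and the coefficients below to $\RR^2$ with the same regularity, and define
$$W=T^0_{V/|V|^2}\,k-T^0_{\na\rho/|\na\rho|^2}\,\rho .$$
By Lemma \ref{lempara}, for $\xi\in\RR^2$,
\begin{equation}\label{DW}
(\delta DW)\xi=\frac V{|V|^2}\,(\delta V\cdot\xi)-\frac{\na\rho}{|\na\rho|^2}\,(\delta\na\rho\cdot\xi)+O(\ell(r)|\xi|).
\end{equation}
Since $V\cdot\na\rho=0$, we have $\delta\na\rho\cdot V=-\na\rho\cdot\delta V+O(r)$. Taking $\xi=V$ in \eqref{DW} shows that \eqref{contr} holds for $V$.

\medskip
{\bf b)} We claim that
\begin{equation}\label{WG}
\delta DW=\delta\Gamma+O(\epsilon)\quad\hbox{for }r\le d/16,\qquad\hbox{where }\epsilon=r/d+d^{-1/2}\ell(r).
\end{equation}
Lemma \ref{lemint} with $R=d/4$ gives $\delta V=(\delta\Gamma)V+O(\epsilon)$. The factor $(\vp/\rho)^a$ has gradient $O(1/d)$, and $\delta c=-c\tr\delta\Gamma+O(r)$. Every symmetric $2\times2$ matrix $S$ satisfies $\mathsf JS-(\tr S)\mathsf J=-S\mathsf J$. So \eqref{rho} implies $\delta\na\rho=-(\delta\Gamma)\na\rho+O(\epsilon)$. We insert both expansions in \eqref{DW} and use the symmetry of $\delta\Gamma$. The two terms become the components of $(\delta\Gamma)\xi$ in the frame $(V,\na\rho)$, which proves \eqref{WG}.

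\medskip
{\bf c)} Let $z_0\in\D\Omega$ be a point nearest to $z$. Both $v(z_0)$ and $V(z_0)$ are tangent, so $v(z_0)=qV(z_0)$ with $|q|\le C$. By a), it remains to prove \eqref{contr} for $w=v-qV$ at the pair $z,z'$. Proposition \ref{propB} ii) gives $|w|\le C\ell(|\cdot-z_0|)$.

If $r\ge d/16$, then $w(z)$ and $w(z')$ are $O(\ell(r))$, which suffices. If $r<d/16$, we use Lemma \ref{lemint} with $R=d/4$ and $M=C\ell(d)$. Since $r\ell(d)/d\le\ell(r)$, it gives $\delta w=(\delta\Gamma)w+O(\ell(r))$. By \eqref{WG}, replacing $\delta\Gamma$ by $\delta DW$ costs $O(\epsilon\,\ell(d))=O(\ell(r))$. \qed

\subsection{Proof of Theorem \ref{thEll}}

To a bounded continuous matrix field $\Phi$ we associate the map $H$ with components
$$H_i(z)=z_i-\sum_kT^J_{\Phi_{ik}}W_k(z).$$
By Lemma \ref{lempara}, for $J$ large, $\Phi\mapsto DH$ is a contraction of the ball $\|\Phi-I\|_{L^\infty}\le1/2$. At the fixed point, $H$ is a bi-Lipschitz diffeomorphism and $\Phi=DH\in C^{1/2}$. The same lemma then gives $\delta DH=-DH\,\delta DW+O(\ell(r))$. With \eqref{holder} and \eqref{contr},
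$$\delta(DH\,v)=(\delta DH)v+DH\,\delta v+O(r)=O(\ell(r)).$$
This is \eqref{LL}. \qed

\section{Proof of the well-posedness theorem}

\noindent{\bf Regularity of weak solutions.}
Let $f\in C^0([0,T];L^\infty_{w*})$ and $v=b^{-1}\na^\perp Kf$. By \eqref{holder} and Ascoli's theorem, weak-$*$ convergence of $f$ implies uniform convergence of $v$. So $v$ is continuous. By \eqref{LL}, the field $(DH\,v)\circ H^{-1}$ is log-Lipschitz in space. Extend it to a bounded continuous field on $[0,T]\times\RR^2$ with the same property, and pull it back by $H$. By Osgood's theorem, this extension of $v$ has unique trajectories, which form a flow of homeomorphisms $Z(t,\cdot)$.

By the superposition principle \cite[Theorem 8.2.1]{AGS}, a narrowly continuous family of finite nonnegative measures which solves the continuity equation with a bounded field is a superposition of trajectories. Here it is therefore transported by $Z$. The measure $b1_\Omega\,dz$ is a stationary solution, because $bv=\na^\perp\Psi$ with $\Psi\in H^1_0$. So $Z$ preserves this measure and its support $\overline\Omega$. Now apply the principle to $(\omega+\|\omega\|_{L^\infty})b1_\Omega\,dz$. It shows that, for this $v$, the only $\omega$ satisfying i) and iii) of Definition \ref{def} is $\omega(t)=\omega_0\circ Z(t,\cdot)^{-1}$. This proves part i) of Theorem \ref{thWP}.

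\medskip
\noindent{\bf Existence.}
Consider the functions $\omega\in C^0([0,T];L^\infty_{w*})$ such that $|\omega|\le\|\omega_0\|_{L^\infty}$ and
$$\Big|\int_\Omega b\,(\omega(t)-\omega(s))\,\phi\Big|\le C\|\omega_0\|_{L^\infty}^2\|\na\phi\|_{L^\infty}|t-s|,\qquad\phi\in C^1(\overline\Omega).$$
They form a compact convex metrizable set. To such an $\omega$ we associate $\omega_0\circ Z^{-1}$, where $Z$ is the flow of $b^{-1}\na^\perp K(b\omega)$. If $C$ is large, this map preserves the set, by \eqref{holder}. It is continuous, by the uniform convergence of the velocities and the uniqueness for the linear equation. The Schauder--Tychonoff theorem gives a solution on $[0,T]$, for any $T$. These solutions are compatible, by the uniqueness proved next.

\medskip
\noindent{\bf Uniqueness.}
We follow the Lagrangian scheme of Loeper \cite{Lo}. For two solutions with the same datum, let
$$Q(t)=\int_\Omega|H(Z^1)-H(Z^2)|^2\,b\,dz .$$
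Extend $\Phi=K(b\omega^1-b\omega^2)$ by zero, and let $\Phi^*$ be the Hardy--Littlewood maximal function of $|\na\Phi|$. Outside a null set, $|\Phi(z)-\Phi(z')|\le C|z-z'|(\Phi^*(z)+\Phi^*(z'))$. Since the flows preserve $b\,dz$ and $b$ is bounded,
\begin{align*}
\|\sqrt b\,(v^1-v^2)\|_{L^2}^2&=\int_\Omega\omega_0\,\big(\Phi(Z^1)-\Phi(Z^2)\big)\,b\,dz\\
&\le CQ^{1/2}\|\na\Phi\|_{L^2}\le CQ^{1/2}\|\sqrt b\,(v^1-v^2)\|_{L^2}.
\end{align*}
Now $\D_tH(Z^\nu)=(DH\,v^\nu)(Z^\nu)$ for $\nu=1,2$. We use \eqref{LL}, the bound $s\ell(s)\le C\ell(s^2)$ and Jensen's inequality:
$$Q'\le C\ell(Q)+CQ^{1/2}\|\sqrt b\,(v^1-v^2)\|_{L^2}\le C\ell(Q).$$
As $Q(0)=0$, Osgood's lemma gives $Q\equiv0$.

If the data converge weak-$*$, the solutions stay in a compact set of the above type. Every limit point is a solution, hence the unique one. So the velocities converge uniformly, and so do the flows, by \eqref{LL} and Osgood's lemma. \qed

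\section{Two lakes with rough patches}

We now turn to Theorem \ref{thNU}. Fix a large integer $n_0$, and set
\begin{equation}\label{param}
\begin{gathered}
R_n=(n!)^{-2},\qquad x_n=n^{-5},\qquad w_n=n^{-40},\\
M_n=n^{13},\qquad L_n=12M_n^2R_n .
\end{gathered}
\end{equation}
The rough patches are the disjoint rectangles
$$\Pi_j=[x_j-w_j,x_j+w_j]\times[0,R_{j-1}/4],\qquad j>n_0 .$$
We keep those with $j\le N$, where $n_0<N\le\infty$. From now on, constants are independent of $n_0$, of $N$ and of the indices, and $\approx$ means comparability up to such constants. The symbol $o(1)$ denotes a quantity which tends to $0$ as $n_0\to\infty$, uniformly in everything else.

\subsection{Reduction to a common model}

Let $B_r^+=B(0,r)\cap\{y>0\}$. Both examples will be reduced to a system
\begin{equation}\label{model}
\D_t(m\omega)+\div(\omega\na^\perp\psi)=0,\qquad-\div(A\na\psi)=m\omega,\qquad\psi_{|\D\cD}=0,
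\end{equation}
in a fixed bounded domain with $B_{10}^+\subset\cD\subset\{y>0\}$. In these coordinates the velocity is $v=m^{-1}\na^\perp\psi$ and the invariant measure is $m\,dz$. The coefficients will have the following properties.

\begin{itemize}
\item[(P1)] $A=A^0+\mathrm{diag}(\beta,0)$. The matrix $A^0$ is fixed, bounded below, and equal to $I$ on $B_{10}^+$. The function $\beta$ is supported in $\bigcup\Pi_j$, and $\|\beta\|_{C^{1/3}}=o(1)$.

\item[(P2)] On $B_{10}^+$, $m=\prod_{n_0<j\le N}m_j$, with $m_j$ smooth and $|m_j-1|\le R_j^{1/3}$. Outside $\Pi_j$, $|m_j-1|+|\na m_j|\le R_j^3$.

\item[(P3)] The \emph{delay} $\tau_j(x,y)=\int_0^x(m_j(s,y)-1)\,ds$ satisfies
\begin{gather*}
|\tau_j|+R_j|\D_y\tau_j|\le CL_{j-1},\\
\tau_j=L_{j-1}\,g(y/R_j)+O(R_j)\quad\hbox{for }x\ge x_j+w_j .
\end{gather*}
Here $g$ is a fixed Lipschitz function with $g(s)=e^{-s}$ on $[1/2,3]$ and $g(0)\in\{0,1\}$.
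\end{itemize}
By (P2), $\tau_j$ and $\D_y\tau_j$ are $O(R_j^3)$ when $x<x_j-w_j$ or $y>R_{j-1}/4$. In both examples the lake is smooth when $N<\infty$, and $m$ and $\beta$ converge uniformly as $N\to\infty$.

\medskip
\noindent{\it The rough shore.}
Take $\cD$ smooth and convex, and identify $z$ with $x+iy$. Let
$$F_j(z)=\eps_j\exp\Big(-\frac{j^2(z-x_j)^2}{2w_j^2}+\frac{iz}{2R_j}\Big),\qquad\sqrt\pi\,\eps_j^2\,\frac{w_j}j=L_{j-1}.$$
Then $\eps_j\le j^{35}R_j^{1/2}$, and on $\overline\cD$
$$|F_j^{(k)}|\le C_k\,\eps_jR_j^{-k}\exp\Big(-\frac{j^2(x-x_j)^2}{2w_j^2}-\frac y{4R_j}\Big).$$
Outside $\Pi_j$ the exponential is at most $e^{-j^2/16}$, which decays faster than any power of $R_j$.

Define $\Theta$ by $\Theta(0)=0$ and $\Theta'=\prod_{n_0<j\le N}(1+F_j)$. Since $\Theta'=1+o(1)$ and $\cD$ is convex, $\Theta$ is a bi-Lipschitz conformal map onto a domain $\Omega$. For $N=\infty$ it is smooth on $\overline\cD\setminus\{0\}$, and the modulus of continuity of $\Theta'$ is at most
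\begin{equation}\label{modulus}
C\sum_jj^{35}R_j^{1/2}\min(1,r/R_j)\le C\mu(r).
\end{equation}
The Euler equations in $\Omega$ become \eqref{model} with $A=I$ and $m=|\Theta'|^2$. So (P1) and (P2) hold, with $m_j=1+2\operatorname{Re}F_j+|F_j|^2$.

An integration by parts gives $\int_0^xF_j(s+iy)\,ds=O(R_j)$. The $y$-derivative of this integral is $O(\eps_j)$, because $\D_yF_j=i\D_xF_j$. Moreover $|\D_y|F_j|^2|\le C|F_j|^2/R_j$ on $\cD$, and for bounded $y\ge0$,
$$\int_\RR|F_j|^2dx=L_{j-1}\,e^{-y/R_j+j^2y^2/w_j^2}=L_{j-1}\,e^{-y/R_j}+O(R_j).$$
This proves (P3) with $g(s)=e^{-s}$.

\medskip
\noindent{\it The rough bottom.}
After a dilation, we work in $\Omega=B(0,20)$. Let $b^0=c^0(400-|z|^2)^a$, where $c^0$ is smooth, radial, positive, and such that $b^0=1$ on $B(0,10)$. We modify $b^0$ in small cells.

The unit cell is $]-\frac12,\frac12[\,\times\,]0,4[$. Let $\kappa=\kappa_1(x)\kappa_2(y)$ be smooth and compactly supported in it. We take $\kappa_1$ odd with $\int((\kappa_1')^2+\kappa_1^2/4)=1$, and $\kappa_2=e^{-y/2}$ on $[1/2,3]$. Then $g(y)=\int|\na\kappa|^2dx$ equals $e^{-y}$ on $[1/2,3]$, and $g(0)=0$.

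For small $\eps$, let $k=x+\eps\kappa$. The integral curves of $\na k$ solve $dy/dx=\eps\D_y\kappa/(1+\eps\D_x\kappa)$. The right-hand side is odd in $x$, so each curve leaves the cell at the height at which it entered. Let $h(x,y)$ be this height for the curve through $(x,y)$. Then $(k,h)$ is a diffeomorphism of the cell, equal to the identity near its boundary and $O(\eps)$-close to the identity in $C^2$. Since $\na h\perp\na k$,
$$\na^\perp h=b\,\na k,\qquad b:=\D_yh/\D_xk=1+O(\eps)\hbox{ in }C^1 .$$
We take this $b$ as the depth. In the coordinates $(k,h)$,
\begin{gather*}
b\,dx\,dy=m\,dk\,dh,\qquad m=|\na k|^{-2},\\
b^{-1}|\na\psi|^2\,dx\,dy=\big(b^{-2}(\D_k\psi)^2+(\D_h\psi)^2\big)\,dk\,dh .
\end{gather*}
So the lake equations take the form \eqref{model}, with $\beta=b^{-2}-1$. Along $\dot z=\na k$ we have $dt=m\,dk$ and $\frac d{dt}(2x-k)=1-\eps^2|\na\kappa|^2$. Across the cell, $k$ and $2x-k$ both increase by $1$. Hence
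\begin{equation}\label{cell}
\int_{-1/2}^{1/2}(m-1)\,dk=\eps^2\int|\na\kappa|^2dt=\eps^2g(h)+O(\eps^3),
\end{equation}
where the remainder is estimated in $C^1$ as a function of $h$.

For $n_0<j\le N$, scale the cell by $R_j$ and place $\lfloor w_j/R_j\rfloor$ copies side by side in $[x_j,x_j+w_j]\times[0,4R_j]\subset\Pi_j$. Choose $\eps=\eps_j$ so that $\eps_j^2R_j\lfloor w_j/R_j\rfloor=L_{j-1}$. Again $\eps_j\le j^{35}R_j^{1/2}$. Insert the mirror images in $\{y<0\}$, and keep $b=b^0$, $(k,h)=(x,y)$ elsewhere. By \eqref{modulus}, the factor $c=c^0b/b^0$ has the regularity stated in Theorem \ref{thNU}. The map $(k,h)$ is a $C^1$ diffeomorphism, also for $N=\infty$.

We consider vorticities which are odd in $y$. For $N<\infty$, uniqueness shows that this symmetry persists, so the flow preserves the upper half disc $\cD$. Renaming $(k,h)$ as $(x,y)$, we obtain \eqref{model} with $A^0=I/b^0$. Properties (P1) and (P2) are clear. Property (P3) follows by summing \eqref{cell}, since $\eps_jL_{j-1}\le R_j$, and an incomplete cell contributes $O(\eps_jR_j)$ to $\tau_j$ and $O(\eps_j)$ to $\D_y\tau_j$.

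\subsection{Uniform estimates for the velocity}

Let $G$ and $G^0$ be the Dirichlet Green functions of $A$ and $A^0$ in $\cD$.

\begin{lem}\label{lemG}
For $z,z'\in\overline{B_2^+}$ and $r=|z-z'|>0$,
\begin{equation}\label{G1}
|\na_z\na_{z'}G|\le Cr^{-2},\qquad|\na_zG|\le C\min(r^{-1},\,y'r^{-2}).
\end{equation}
The same bounds hold for $G-G^0$ with $o(1)$ in place of $C$. Moreover,
\begin{equation}\label{G2}
\D_xG=\frac2\pi\,\frac{yy'(x'-x)}{r^2\,(r^2+4yy')}+O(y')+o(y'r^{-2}).
\end{equation}
\end{lem}

\begin{proof}
Let $z,z'\in B_6^+$, and let $F\in L^2$ be supported in $B'=B(z',r/4)\cap\cD$. The solution of $\div(A\na\psi)=\div F$ satisfies $\|\na\psi\|_{L^2}\le C\|F\|_{L^2}$. By Schauder's estimate, $|\na\psi(z)|\le Cr^{-1}\|F\|_{L^2}$. By duality, $\|\na_{z'}\na_zG(z,\cdot)\|_{L^2(B')}\le C/r$. Schauder's estimate in $z'$ now gives the first bound. If $\psi^0$ is the solution for $A^0$, then $\div(A\na(\psi-\psi^0))=-\D_x(\beta\D_x\psi^0)$. So each of these steps, applied to the difference, gains a factor $\|\beta\|_{C^{1/3}}$.

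Since $\na_zG=0$ for $y'=0$, the second bound follows by integrating the first along a path from $z'$ to the axis. If $y'\le r/2$, go straight down. Otherwise, follow the circle $\D B(z,r)$ to the axis or to its lowest point, and then go down.

Finally, $G^0$ differs from the Green function of the half plane by a function which is harmonic in each variable in $B_{10}^+$ and vanishes when $yy'=0$. This gives \eqref{G2}.
\end{proof}

Define the \emph{free region}
$$\cF=\Big\{z\in B_2^+:\ \dist\Big(z,\bigcup_{j>n_0}\Pi_j\Big)>y/4\Big\}.$$

\begin{lem}\label{lemV}
Let $|\omega|\le1$ be supported in $B_2^+$. The associated $\psi$ is bounded in $C^{1,1/3}(\overline{B_2^+})$. On this set,
\begin{equation}\label{V1}
|\D_x\psi(z)|\le C\ell(y),\qquad|\na\psi(z)-\na\psi(z')|\le C\ell(|z-z'|+y+y').
\end{equation}
Moreover,
\begin{equation}\label{V2}
|v(z)-v(z')|\le C\ell(|z-z'|)\qquad\hbox{for }z,z'\in\cF .
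\end{equation}
\end{lem}

\begin{proof}
The first claim is Schauder's estimate. By (P1), the function $y$ solves the homogeneous equation in $B_{10}^+$. Apply Proposition \ref{propB} ii), with $a=0$ and $\alpha=1/3$, to $\tilde\psi=\psi-\D_y\psi(x_0,0)\,y$. We get $|\na\psi(z')-\na\psi(x_0,0)|\le C\ell(|z'-(x_0,0)|)$, which implies \eqref{V1}.

Two points outside $\Pi_j$ can be joined outside $\Pi_j$ by a path of comparable length. So $m$ is uniformly Lipschitz on $\cF$, and it suffices to prove \eqref{V2} for $\na\psi$. If $r=|z-z'|\ge y/16$, use \eqref{V1}. Otherwise take $x_0=x$. In $B(z,y/4)$ the function $\tilde\psi$ has bounded Laplacian and gradient $O(\ell(y))$. The increment of its gradient is thus at most $C\ell(r)+Cr\ell(y)/y\le C\ell(r)$.
\end{proof}

\section{Proof of the non-uniqueness theorem}

Until the last subsection, $N$ is finite, so that Theorem \ref{thWP} applies. We set $\tau_j=0$ for $j>N$. For $n\ge n_0$ and $1\le i\le M_n$, define the boxes
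$$\Sigma_{n,i}=[\xi_{n,i}-R_n,\xi_{n,i}+R_n]\times[R_n,2R_n],\qquad\xi_{n,i}=-\tfrac14L_n-iM_nR_n .$$
Note that $-L_n/3\le\xi_{n,i}\le-L_n/4$. Let $z_{n,i}$ be the centre of $\Sigma_{n,i}$, and $\Sigma_n=\bigcup_i\Sigma_{n,i}$. The rectangle $\cC_n=[-L_n,L_n]\times[0,2R_n]$ contains all the $\Sigma_k$ with $k\ge n$. Let $\Sigma_*$ be the disc with centre $(0,1)$ and radius $1/4$. We consider data in
$$\cK=\Big\{1_{\Sigma_*}+\sum_{n_0<n\le N}\omega_n\ :\ 0\le\omega_n\le1_{\Sigma_n}\Big\}.$$
The vortex $\Sigma_*$ drives the boxes through the patches, the smallest patch first. We shall choose the datum so that, after crossing $\Pi_{n+1}$, the vorticity of $\Sigma_{n+1}$ lands next to the boxes of $\Sigma_n$ and deflects them. In a second solution it will miss them, for every $n$.

\subsection{Trajectories}

Let $Z=(X,Y)$ be the flow for a datum in $\cK$, and write $Z(t,0)=(P(t),0)$. By Lemma \ref{lemV}, there is a uniform $T>0$ such that, for $t\le T$, the trajectories from $B^+_{3/2}$ stay in $B_2^+$ and those from $\Sigma_*$ stay in $\{y\ge1/2\}$, hence in $\cF$.

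On the axis $\D_yG\ge0$. If in addition $y'\ge1/2$, then $\D_yG\ge1/C$, by Hopf's lemma for $G^0$ and Lemma \ref{lemG}. Thus $\dot P\approx1$ on $[0,T]$. Define the times $\sigma_n<\sigma_n'$ by $P(\sigma_n)=x_n-2w_n$ and $P(\sigma_n')=x_n+2w_n$. They satisfy
\begin{equation}\label{times}
\sigma_n\approx n^{-5},\qquad\sigma_n'-\sigma_n\approx w_n,\qquad\sigma_n-\sigma_{n+1}'\approx n^{-6}.
\end{equation}
We shall often use that $\ell(s)\le n^2s$ for $s\ge R_n^2$. Since $|\dot Y|\le C\ell(Y)$, we have, for $z\in\cC_n$ and $t=O(n^{-5})$,
\begin{equation}\label{height}
|\dot Y|\le Cn^2R_n,\qquad Y=y+o(R_n).
\end{equation}
Likewise, suppose that two trajectories stay in $\cF$ between the times $t_1\le t_2=O(n^{-5})$. By \eqref{V2} and Gronwall's lemma, their difference $\zeta$ satisfies
\begin{equation}\label{rigid}
\zeta(t_2)=\zeta(t_1)+o(|\zeta(t_1)|+R_n).
\end{equation}

In the next lemma, $(X,Y)$ and $(X',Y')$ are the trajectories from $z$ and $z'$.

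\begin{lem}\label{lemT}
Let $n_0\le n\le N$.

{\rm i)} For $z\in\cC_n$ and $t\le\sigma_n$, one has $|X-P|\le CL_n$. The trajectories from $\Sigma_n$ lie in $\cF$ for $t\le\sigma_n$, and those from $\Sigma_{n+1}$ lie in $\cF$ for $\sigma'_{n+1}\le t\le\sigma_n$.

\noindent Suppose now that $n<N$ and $z=(x,y)\in\Sigma_n$.

{\rm ii)} If $z'\in\cC_{n+1}$ and $t\le\sigma_{n+1}$, then $X'-X=-x+o(L_n)\ge L_n/5$. If $z'\in\cC_{n+2}$ and $\sigma_{n+1}'\le t\le\sigma_n$, then $|X'-X|\ge L_n/5$.

{\rm iii)} If $z'\in\Sigma_{n+1}$ and $\sigma_{n+1}-w_n\le s\le\sigma_{n+1}$, then
\begin{equation}\label{kick}
(X'-X)(\sigma'_{n+1})=(X'-X)(s)-L_n\,e^{-Y'(s)/R_{n+1}}+O(R_{n+1}).
\end{equation}
\end{lem}

\begin{proof}
Let $\tau=x+\sum_{j>n}\tau_j$, so that $|\tau-x|\le CL_n$. For $z\in\cC_n$, put $e(t,z)=\tau(Z(t,z))-\tau(P(t),0)$. Then $e(0,z)=x+O(R_n^3)$. Along any trajectory,
$$\frac d{dt}\tau(Z)=\frac{\D_x\tau}m\,\D_y\psi+\D_y\tau\;\dot Y .$$
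Distinguishing $y\le R_{j-1}/4$ and $y>R_{j-1}/4$, we see that $|\D_y\tau_j|\,\ell(y)\le Cj^4L_{j-1}$. So the last term is $O(n^4L_n)$. The patches being disjoint, (P2) gives
$$\D_x\tau/m=\prod_{n_0<j\le n}m_j^{-1}+O(R_n^3).$$
As long as $t\le\sigma_n$ and $|X-P|<w_n$, both points lie in $\{x<x_n-w_n\}$, where this product is uniformly Lipschitz. By \eqref{V1} and \eqref{height}, $|\dot e|\le Cn^2|e|+Cn^4L_n$. Gronwall's lemma gives $|e|\le CL_n$, hence $|X-P|\le CL_n<w_n/2$. By continuity these bounds hold on all of $[0,\sigma_n]$, and there
\begin{equation}\label{e}
|\dot e|\le Cn^4L_n,\qquad e(t,z)=x+o(L_n).
\end{equation}
The assertions on $\cF$ in i) follow from $|X-P|\le CL_n$ and \eqref{height}.

Let $z\in\Sigma_n$. Its trajectory passes above the $\Pi_j$ with $j>n$, so $\tau(Z)=X+O(R_n^3)$. For $z'\in\cC_{n+1}$, \eqref{e} and $L_{n+1}=o(L_n)$ give
$$X'-X=-x-\tau_{n+1}(X',Y')+o(L_n).$$
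For $t\le\sigma_{n+1}$ the delay is $O(R_n^3)$. For $t\ge\sigma'_{n+1}$ and $z'\in\cC_{n+2}$, it is $g(0)L_n+o(L_n)$, because $Y'=o(R_{n+1})$. Since $g(0)\in\{0,1\}$, this proves ii).

Finally let $z'\in\Sigma_{n+1}$. Between the times $s$ and $\sigma_{n+1}'$, the quantities $e(t,z')-e(t,z)$ and $L_nY'/R_{n+1}$ vary by at most $Cn^4w_nL_n\le R_{n+1}$. The delays $\tau_j(X',Y')$ with $j>n+1$ are $O(R_j^3)$. The delay $\tau_{n+1}(X',Y')$ is $O(R_{n+1}^3)$ at time $s$, and is given by (P3) at time $\sigma_{n+1}'$. This proves \eqref{kick}.
\end{proof}

\subsection{Choice of the initial vorticity}

Fix a continuous function $\chi$ with $1_{[4,5]}\le\chi\le1_{[3,6]}$. Given a datum in $\cK$, define for $n_0\le n<N$ the \emph{clouds}
$$\chi_{n,i}(z')=1_{\Sigma_{n+1}}(z')\ \chi\Big(\frac{X(\sigma_{n+1}',z')-X(\sigma_{n+1}',z_{n,i})}{R_n}\Big).$$
By \eqref{rigid}, the abscissas of the trajectories from $z_{n,i}$ and $z_{n,k}$ stay at least $|i-k|M_nR_n/2$ apart up to time $\sigma_n$. So the clouds have disjoint supports, and
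$$\omega_0\mapsto1_{\Sigma_*}+\sum_{n,i}\chi_{n,i}$$
maps $\cK$ into itself. This map is weak-$*$ continuous, by Theorem \ref{thWP} iii) and $\dot P\approx1$. As $\cK$ is convex and weak-$*$ compact, there is a fixed point $\omega_0^1$. From now on, $\chi_{n,i}$ denotes its clouds. Put
$$\lambda_n=n^{-19}R_n,\qquad\eta_n=n^{-6}\lambda_n .$$
These will be the speed induced by a cloud and the resulting deflection.

\begin{lem}\label{lemmass}
One has $\displaystyle R_{n+1}\int\chi_{n,i}\,m\,dz\approx M_{n+1}R_{n+1}^3R_n/L_n\approx\lambda_nR_n^2$.
\end{lem}

\begin{proof}
Fix a box $\Sigma_{n+1,k}$ and let $s=\sigma_{n+1}$. By \eqref{height} and \eqref{rigid}, the map $Z(s,\cdot)$ differs on this box from a horizontal translation by $o(R_{n+1})$. By Brouwer's theorem, its image contains the translated box minus a margin of width $o(R_{n+1})$. It is also contained in the translated box enlarged by such a margin.

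By Lemma \ref{lemT} ii) and iii), the argument of $\chi$ on this box is
$$\frac{L_n}{R_n}\big(\vartheta-e^{-Y(s,z')/R_{n+1}}\big)+o(1),$$
where $\vartheta\in[\frac14-o(1),\frac13+o(1)]$ does not depend on $z'$. Since $1<\log3<\log4<2$, the cut-off selects a horizontal strip of thickness $\approx R_{n+1}R_n/L_n$ which crosses the image box. The flow preserves $m\,dz$, and $m\approx1$. So each of the $M_{n+1}$ boxes contributes $\approx R_{n+1}^2R_n/L_n$ to the integral. The last equivalence follows from \eqref{param}.
\end{proof}

\subsection{The cascade}

Let $\omega_0^2\in\cK$ be obtained from $\omega_0^1$ by deleting the vorticity on $\Sigma_N$. Superscripts $\nu=1,2$ refer to the two solutions. Set
$$s_n=\min(\sigma_n^1,\sigma_n^2),\qquad E_n=\Sigma_*\cup\Sigma_{n_0}\cup\dots\cup\Sigma_n .$$

\begin{prop}\label{propC}
There is $C_*$ such that, if $n_0$ is large enough, then for all finite $N$ and $n_0\le n<N$,
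\begin{gather*}
|Z^1-Z^2|\le C_*\eta_n\ \hbox{ on }[0,s_n]\times E_n,\qquad|\sigma_n^1-\sigma_n^2|\le w_n,\\
Y^2-Y^1\ge\eta_n/C_*\ \hbox{ on }\{s_n\}\times\Sigma_n .
\end{gather*}
\end{prop}

\begin{proof}
We argue by downward induction on $n$. For $z\in E_n$ and $t\le\sigma_n^\nu$, let $p^\nu(t,z)$ be the velocity induced at $Z^\nu(t,z)$, in solution $\nu$, by the vorticity coming from $\bigcup_{k>n}\Sigma_k$.

\medskip
{\bf a)} {\it Negligible contributions.} This vorticity has mass $O(M_{n+1}R_{n+1}^2)$ and lies below the height $3R_{n+1}$. By \eqref{G1}, the part of it at distance at least $r$ from a point induces there a velocity $O(\lambda_nL_nR_n/r^2)$. Lemma \ref{lemT} ii), used with the indices $k\le n$, gives $r\ge L_n/5$ in each of the following cases:
\begin{itemize}
\item $z\in E_n\setminus\Sigma_n$;
\item $z\in\Sigma_n$ and $t\le\sigma^\nu_{n+1}$;
\item $z\in\Sigma_n$, $t\ge\sigma'^{\,\nu}_{n+1}$, and the vorticity comes from $\bigcup_{k>n+1}\Sigma_k$.
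\end{itemize}
The velocity is then $O(n^{-26}\lambda_n)$, and its time integral is $o(\eta_n)$. For $z\in\Sigma_n$ and $\sigma^\nu_{n+1}\le t\le\sigma'^{\,\nu}_{n+1}$, we have $r\ge R_n/2$ by \eqref{height}. The time integral is $O(w_nn^{26}\lambda_n)=o(\eta_n)$.

There remains the action of the clouds $\chi_{n,i}$ on $\Sigma_n$ during $I^\nu=[\sigma'^{\,\nu}_{n+1},\sigma_n^\nu]$. On this interval all the trajectories involved lie in $\cF$, so \eqref{rigid} applies. By \eqref{G1} and Lemma \ref{lemmass}, a cloud at distance $r$ induces a velocity $O(\lambda_nR_n^2/r^2)$.

\medskip
{\bf b)} {\it In the first solution the clouds hit.} Let $z\in\Sigma_{n,i}$, $\chi_{n,i}(z')\neq0$ and $t\in I^1$. The definition of the clouds, \eqref{height} and \eqref{rigid} give
$$R_n\le X^1(t,z')-X^1(t,z)\le8R_n,\qquad Y^1(t,z)\approx R_n,\qquad Y^1(t,z')\approx R_{n+1}.$$
By \eqref{G2}, $\D_xG\approx R_{n+1}/R_n^2$ at this pair of points. The clouds with index $k\ne i$ are at distance at least $|i-k|M_nR_n/4$, and together they contribute $o(\lambda_n)$. Hence, on $I^1\times\Sigma_n$, the vector $p^1$ and its vertical component satisfy
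\begin{equation}\label{hit}
|p^1|\le C\lambda_n,\qquad p^1_2\le-\lambda_n/C .
\end{equation}
This step does not use the induction hypothesis, so $C$ does not depend on $C_*$.

\medskip
{\bf c)} {\it In the second solution the clouds miss.} We claim that
\begin{equation}\label{miss}
p^2=o(\lambda_n)\quad\hbox{on }I^2\times\Sigma_n .
\end{equation}
If $n=N-1$, then $p^2=0$. Otherwise, the induction hypothesis allows us to use \eqref{kick} in both solutions with $s=s_{n+1}$. Take $z=z_{n,i}$ and $z'$ with $\chi_{n,i}(z')\ne0$, and subtract the two formulas. The terms $(X'-X)(s)$ differ by at most $2C_*\eta_{n+1}\le R_{n+1}$. Up to constants depending on $C_*$, the difference of the exponential terms is comparable to
$$L_n\eta_{n+1}/R_{n+1}\approx nR_n .$$
In the first solution, the left-hand side of \eqref{kick} lies in $[3R_n,6R_n]$. In the second, its modulus is therefore comparable to $nR_n$. By \eqref{rigid} this persists on $I^2$. Since $nR_n=o(M_nR_n)$, the cloud also stays at distance at least $|i-k|M_nR_n/4$ from every other box $\Sigma_{n,k}$, as transported by $Z^2$. So the clouds together induce a velocity at most $C(C_*)n^{-2}\lambda_n$. This proves \eqref{miss}, $n_0$ being chosen after $C_*$.

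\medskip
{\bf d)} {\it Conclusion.} For $t\le s_n$, let $\varrho(t)=\sup_{E_n}|Z^1-Z^2|$. Let $\tilde v^\nu$ be the velocity induced by the vorticity coming from $E_n$, on which the two data agree. Then
$$|\tilde v^1-\tilde v^2|(t,\zeta)\le C\int_{E_n}\big|\na_zG(\zeta,Z^1(t,z'))-\na_zG(\zeta,Z^2(t,z'))\big|\,m\,dz'\le C\ell(\varrho).$$
For the last inequality, split the integral according to whether $|\zeta-Z^1|\le2\varrho$, and use \eqref{G1} and the invariance of $m\,dz$. The trajectories from $E_n$ lie in $\cF$, where $\tilde v^1$ satisfies \eqref{V2}. Hence, on $[0,s_n]\times E_n$,
\begin{equation}\label{diff}
|\D_t(Z^1-Z^2)-p^1+p^2|\le C\ell(\varrho)\le Cn^2(\varrho+\eta_n).
\end{equation}
By a), \eqref{times}, \eqref{hit} and \eqref{miss}, we have $\int_0^{s_n}(|p^1|+|p^2|)\,dt\le C\eta_n$. Gronwall's lemma gives $\varrho\le C\eta_n$.

Lemma \ref{lemT} i) now yields $|P^1-P^2|(s_n)\le CL_n$. Therefore $|\sigma_n^1-\sigma_n^2|\le CL_n\le w_n$, and $I^1\cap[0,s_n]$ has length $\approx n^{-6}$. The time integral of the right-hand side of \eqref{diff} is $O(n^{-3}\eta_n)$. Integrating the vertical component, we obtain $Y^2-Y^1\ge\eta_n/C-o(\eta_n)$ on $\{s_n\}\times\Sigma_n$. The constants $C$ in this step do not depend on $C_*$. We choose $C_*$ larger than twice each of them, and then $n_0$. This closes the induction.
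\end{proof}

\subsection{Proof of Theorem \ref{thNU}}

We fix $n_0$, and now indicate the dependence on $N$. By Proposition \ref{propC} with $n=n_0$, the two trajectories from a point of $\Sigma_{n_0}$ separate by at least $\eta_{n_0}/C_*$ while they are in $\cF$. By \eqref{V2} and Osgood's lemma, there is $\delta_0>0$, independent of $N$, such that
\begin{equation}\label{gap}
\sup_{[0,T]\times B_2^+}|\na\psi_N^1-\na\psi_N^2|\ge\delta_0 .
\end{equation}

The solutions are global, $0\le\omega_N^\nu\le1$, and $\na\psi^\nu_N$ is bounded in $L^\infty(\RR_+;L^2(\cD))$. By \eqref{model}, $m_N\omega_N^\nu$ is equicontinuous in time with values in $L^\infty_{w*}$. Along a subsequence it converges in this space, hence in $H^{-1}(\cD)$, locally uniformly in time. Since $\beta_N$ converges uniformly, the energy estimate shows that $\psi_N^\nu$ converges in the energy space, locally uniformly in time. We can thus pass to the limit in the weak form of \eqref{model}, with test functions which are $C^1$ up to the boundary.

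We obtain two global solutions for $N=\infty$. They have the same datum, because $\omega^1_{0,N}-\omega^2_{0,N}$ is supported in $\Sigma_N$, whose measure tends to $0$. By Lemma \ref{lemV}, the convergence of $\na\psi_N^\nu$ is uniform on $[0,T]\times B_2^+$. So \eqref{gap} passes to the limit, and the two solutions are distinct.

It remains to return to the physical variables by the $C^1$ diffeomorphisms of Section 6.1. For the rough bottom, we also extend $\omega$ and $\psi$ as odd functions of $y$. In both cases this gives two weak solutions in the sense of Definition \ref{def}. \qed

\end{document}
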